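# Submodular valuations are polynomially far from gross substitutes, and have cube-root sketches

Claude

*Autonomous unpublished manuscript*

## Abstract

Dobzinski, Feige, Feldman and Paes Leme asked how well gross substitutes valuations approximate submodular valuations on $m$ items. The known bounds were $\Omega(\log m/\log\log m)$ and $\tilde O(m^{1/2})$. We show that the ratio is polynomial: it lies between $\tilde\Omega(m^{1/7})$ and $\tilde O(m^{1/3})$. A polynomial lower bound holds even for coverage valuations. The obstruction can be interpreted in Hirai's description of a valuated matroid as a semimodular lattice with a shift automorphism.

The upper bound uses only partition matroids. It therefore also closes the gap between $m^{1/3}$ and $m^{1/2}$ for sketching submodular valuations, for approximating them by coverage valuations, and for learning them from polynomially many samples. In each case the exponent is $1/3$.

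## 1. Introduction

Let $E$ be a set of $m\ge2$ items. A *valuation* is a monotone function $f:2^E\to\mathbb R_{\ge0}$ with $f(\emptyset)=0$. Write $f(T\mid S)=f(S\cup T)-f(S)$. The valuation is *submodular* if $f(T\mid S)$ is non-increasing in $S$. A function $v$ *approximates $f$ within $\alpha$* if, after scaling $v$ by a positive constant, $f(S)\le v(S)\le\alpha f(S)$ for all $S$.

A bundle is *demanded* at prices $p\in\mathbb R^E$ if it maximizes $v(S)-\sum_{g\in S}p_g$. A valuation $v$ is *gross substitutes* (GS) [KC] if the following holds. Whenever $S$ is demanded at $p$ and $p'\ge p$, some bundle demanded at $p'$ contains every item of $S$ whose price is unchanged.

We use three other classes of submodular valuations.

- A *matroid rank sum* is a nonnegative combination of matroid rank functions.
- A *coverage valuation* is a nonnegative combination of functions $S\mapsto\mathbf 1[S\cap P\ne\emptyset]$.
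- An *OXS valuation* maps $S$ to the maximum weight of a matching of items of $S$ to slots in a fixed weighted bipartite graph. OXS valuations are GS [LLN].

### Previous results

**Approximation by GS.** Dobzinski, Feige, Feldman and Paes Leme [DFFP] proved that GS valuations cannot approximate submodular valuations within $o(\log m/\log\log m)$. They also gave an upper bound of $\tilde O(\sqrt m)$. They left open whether their lower bound is tight, and named the true ratio as their main open question. They asked the same question for coverage valuations and for matroid rank sums.

**Sketching and learning.** A *sketch* is an approximation with a description of polynomial size. Goemans, Harvey, Iwata and Mirrokni [GHIM] gave sketches of submodular valuations with ratio $\tilde O(\sqrt m)$; see also [B+, CD]. Balcan and Harvey [BH] proved a lower bound of $\tilde\Omega(m^{1/3})$, already for matroid rank functions. For learning from polynomially many samples (the PMAC model), they proved the bounds $\tilde\Omega(m^{1/3})$ and $O(\sqrt m)$.

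**Approximation by coverage.** Devanur, Dughmi, Schwartz, Sharma and Singh [D+] recorded the bounds $\Omega(m^{1/3}/\log^2m)$ and $O(\sqrt m\log m)$.

I know of no later improvement to any of these exponents.

### New results

**Theorem 1.**

(a) For every large $m$ there is a matroid rank sum on $m$ items for which every GS approximation has ratio $\Omega((m/\log m)^{1/7})$.

(b) There is an absolute constant $c>0$ such that, for every large $m$, there is a coverage valuation on $m$ items for which every GS approximation has ratio $\Omega(m^c)$.

**Theorem 2.** Every submodular valuation $f$ on $m$ items is approximated

(a) within $O(m^{1/3}\log m)$ by a function described by $O(m\log^3m)$ bits together with the integers $\lfloor\log_2 f(g)\rfloor$ for the items $g$ of positive value;

(b) within $O(m^{1/3}\log^3m)$ by an OXS valuation, and hence by a GS valuation;

(c) within $O(m^{1/3}\log^3m)$ by a coverage valuation.

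**Corollary 3.** Submodular valuations can be PMAC-learned from polynomially many samples with ratio $O(m^{1/3}\log m)$, if running time is unrestricted.

Ignoring logarithmic factors, the picture for submodular valuations is now as follows.

| Problem | Previously | Now |
|---|---|---|
| Approximation by GS | between $m^0$ and $m^{1/2}$ | between $m^{1/7}$ and $m^{1/3}$ |
| Sketching | between $m^{1/3}$ and $m^{1/2}$ | $m^{1/3}$ |
| Approximation by coverage | between $m^{1/3}$ and $m^{1/2}$ | $m^{1/3}$ |
| Learning from polynomially many samples | between $m^{1/3}$ and $m^{1/2}$ | $m^{1/3}$ |

Theorem 1 settles whether the GS ratio is polylogarithmic, but I do not determine its exact exponent. Theorem 2 is an existence result. Its sketch cannot in general be found with polynomially many value queries, since the ratio in that model is $\tilde\Theta(\sqrt m)$ [GHIM].

We repeatedly use two standard inequalities for a submodular valuation $u$:

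$$u(T)\le u(A)+\sum_{g\in T}u(g\mid A), \tag{1}$$

$$\sum_{g\in W}u(g\mid W-g)\le u(W). \tag{2}$$

## 2. The shift of a gross substitutes valuation

For a valuation $v$ and $t\ge0$, define
$$v_t(S)=\max_{I\subseteq S}\,\bigl(v(I)-t|I|\bigr).$$
This is a valuation, and $v(S)-t|S|\le v_t(S)\le v(S)$.

**Lemma 4.** If $v$ is GS, then $v_t$ is submodular.

This lemma is not new: it is a case of the submodularity of indirect utility [AM]. What is new is its use as an obstruction to approximation, which can be pictured in Hirai's lattice. We first explain that picture and then give a direct proof.

**The lattice picture.** Let $v$ be an integer-valued GS valuation and let $t$ be an integer. Add a set $E'$ of $m$ dummy items. Then $\omega(B)=v(B\cap E)$, defined on the $m$-subsets $B$ of $E\cup E'$, is a valuated matroid [FY, M]. For an integer vector $x$, put $\mathrm{ht}(x)=\max_B(\omega(B)+x(B))$.

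Let $\mathcal L$ consist of the integer vectors for which every element lies in some maximizing $B$. Hirai [H, §4.3] proves that $\mathcal L$ is a semimodular lattice with height function $\mathrm{ht}$. Its meet is the coordinatewise minimum, and $x\mapsto x+\mathbf 1$ is an automorphism.

Every integer vector $x$ has a least point $\bar x\in\mathcal L$ above it, and $\mathrm{ht}(\bar x)=\mathrm{ht}(x)$. Indeed, adding $1$ to a coordinate that lies in no maximizer leaves the maximum unchanged, and repeating this ends in $\mathcal L$.

Let $x_S$ be $0$ on $S\cup E'$ and a large negative constant elsewhere. Put $o=\bar x_\emptyset$ and $y_g=\bar x_{\{g\}}$. Then
$$v(S)=\mathrm{ht}\Bigl(o\vee\bigvee_{g\in S}y_g\Bigr),\qquad v_t(S)=\mathrm{ht}\Bigl(o\vee\bigvee_{g\in S}(y_g-t\mathbf 1)\Bigr).$$
Heights of joins in a semimodular lattice are submodular. So one shift erases an error of $t$ in every item at once, however many items there are, and preserves submodularity. We will show that general submodular valuations admit no such operation, even approximately.

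*Proof of Lemma 4.* Let $S\subseteq T$, $g\notin T$ and $\delta=v_t(g\mid T)$. We must show $v_t(g\mid S)\ge\delta$, and may assume $\delta>0$.

Price the items of $T$ at $t$, the item $g$ at $t+\delta$, and all other items at some $P>\max(t,v(E))$. Items of price $P$ are never demanded. The maximum utility is $v_t(T)=v_t(T+g)-\delta$, and it is attained by a bundle containing $g$.

Now raise the prices on $T\setminus S$ to $P$. By GS, some demanded bundle $J\subseteq S+g$ contains $g$. Its utility is at least that of every subset of $S$. Hence
$$v_t(S+g)-\delta\ \ge\ v(J)-t|J|-\delta\ \ge\ v_t(S).\qquad\square$$

**Lemma 5.** Suppose a GS valuation approximates $f$ within $\alpha$, and let $\varepsilon>0$. Then there is a submodular valuation $u$ with the following properties.

(i) $f(S)-\alpha\varepsilon|S|\le u(S)\le\alpha f(S)$ for all $S$.

(ii) If $f(I)\le K+\varepsilon|I|$ for all $I\subseteq A$, then $u(A)\le\alpha K$.

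*Proof.* Let $f\le v\le\alpha f$ with $v$ GS, and take $u=v_{\alpha\varepsilon}$. Part (i) is immediate. For (ii), every $I\subseteq A$ satisfies $v(I)-\alpha\varepsilon|I|\le\alpha(f(I)-\varepsilon|I|)\le\alpha K$. $\square$

The bound in (ii) does not depend on $|A|$. This is the only consequence of GS that the lower bounds need.

## 3. Proof of Theorem 1(a)

Fix an integer $q\ge2$ and a set $\Lambda$ of $90q^5$ *lines*. Put
$$\beta=\lceil\log_2(4|\Lambda|)\rceil,\qquad b=4\beta,\qquad R=qb,\qquad M=q^2b.$$

### 3.1 An incidence structure

**Lemma 6.** There are a set $X$ of *points* and $M$-subsets $X_\ell\subseteq X$, for $\ell\in\Lambda$, such that every point lies in exactly $q^2$ of the sets $X_\ell$, and
$$\Delta(J):=\sum_{\ell\in J}|X_\ell|-\Bigl|\bigcup_{\ell\in J}X_\ell\Bigr|\le\frac{b|J|}{4}\qquad\text{for all }J\subseteq\Lambda\text{ with }|J|\le4q.$$

*Proof.* Let $s=90q^3$. Take $M$ independent uniformly random partitions of $\Lambda$ into $s$ labelled classes of size $q^2$. The points are the $Ms$ labelled classes, and $X_\ell$ is the set of classes containing $\ell$.

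Fix $J$ with $1\le j=|J|\le4q$. In each partition, expose the classes of the members of $J$ one at a time. Call a step a *repeat* if its class has already appeared. There are $Mj$ steps, and $\Delta(J)$ is the number of repeats.

After $h<j$ steps in a partition, the conditional probability of a repeat is at most
$$\frac{h(q^2-1)}{sq^2-h}\le \frac hs\le\frac{4q}{s}.$$
Therefore
$$\Pr[\Delta(J)\ge\beta j]\le\binom{Mj}{\beta j}\Bigl(\frac{4q}s\Bigr)^{\beta j}\le\Bigl(\frac{16e}{90}\Bigr)^{\beta j}\le2^{-\beta j}.$$
The sum over all $J$ is at most $\sum_{j\ge1}|\Lambda|^j2^{-\beta j}\le\sum_{j\ge1}4^{-j}<1$. $\square$

### 3.2 A family of matroids

The next lemma adapts the matroid construction of Balcan and Harvey [BH]. We apply it to arbitrary subsets of the lines. A similar rank formula appears in [ENN].

**Lemma 7.** For every choice of subsets $Y_\ell\subseteq X_\ell$, there is a matroid on $X$ whose rank function $r$ satisfies, for all $\ell$,
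$$r(Y_\ell)\le b,\qquad r(X_\ell\setminus Y_\ell)=\min(R,|X_\ell\setminus Y_\ell|).$$

*Proof.* Write $Y(J)=\bigcup_{\ell\in J}Y_\ell$ and define
$$\phi(J,S)=|S\cup Y(J)|+\sum_{\ell\in J}(b-|Y_\ell|),\qquad r(S)=\min\Bigl(R,\ \min_{|J|\le2q}\phi(J,S)\Bigr).$$
The function $\phi$ is a coverage function plus an additive function. It is therefore jointly submodular in $(J,S)$.

A point on $d\ge1$ lines of $J$ contributes $d-1$ to $\Delta(J)$. Hence $\sum_{\ell\in J}|Y_\ell|-|Y(J)|\le\Delta(J)$, which gives
$$\phi(J,S)\ge\tfrac34b|J|+|S\setminus Y(J)|\qquad(|J|\le4q). \tag{3}$$
In particular $r(\emptyset)=0$. Also $\phi(J,S)>R$ when $2q<|J|\le4q$. Thus $r(S)\le\phi(J,S)$ for all $|J|\le4q$.

Adding a point to $S$ increases $r(S)$ by $0$ or $1$. To check submodularity, take $S,T\subseteq X$. If $r(S)=R$ or $r(T)=R$, the inequality follows from monotonicity. Otherwise $r(S)=\phi(J,S)$ and $r(T)=\phi(J',T)$ with $|J|,|J'|\le2q$. Then
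$$r(S)+r(T)\ge\phi(J\cup J',S\cup T)+\phi(J\cap J',S\cap T)\ge r(S\cup T)+r(S\cap T).$$
So $r$ is a matroid rank function.

We have $r(Y_\ell)\le\phi(\{\ell\},Y_\ell)=b$. Finally, let $D=X_\ell\setminus Y_\ell$ and $1\le|J|\le2q$. Every point of $D\cap Y(J)$ lies on $\ell$ and on a line of $J-\ell$. Hence
$$|D\cap Y(J)|\le\Delta(J+\ell)\le b(|J|+1)/4\le b|J|/2.$$
By (3), $\phi(J,D)\ge|D|=\phi(\emptyset,D)$. So $r(D)=\min(R,|D|)$. $\square$

### 3.3 The valuation

The items are the pairs $(x,\ell)$ with $x\in X_\ell$. Their number is
$$m=M|\Lambda|=\Theta(q^7\log q).$$
Let $\pi(x,\ell)=x$. Let $\Omega$ be a random set containing each item independently with probability $1/q$. Let $r_\Omega$ be the rank function of Lemma 7 for the sets
$$Y_\ell=\{x\in X_\ell:(x,\ell)\notin\Omega\}.$$
Define
$$f(S)=q\,\mathbb E\,r_\Omega\bigl(\pi(S\cap\Omega)\bigr).$$
For fixed $\Omega$, the map $S\mapsto r_\Omega(\pi(S\cap\Omega))$ is a matroid rank function. Items outside $\Omega$ are loops, and items of $\Omega$ at the same point are copies of that point. So $f$ is a matroid rank sum.

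Let $W_x$ be the set of items at the point $x$, and let $H_\ell$ be the set of items on the line $\ell$. Put
$$A_\ell=\bigcup_{x\in X_\ell}W_x\setminus H_\ell.$$
We need three estimates.

1. **$f(W_x)\le q$.** This holds because $\pi(W_x)$ is a single point.

2. **$f(H_\ell)\ge M/2$.** Here $\pi(H_\ell\cap\Omega)=X_\ell\setminus Y_\ell$. The size $Z$ of this set is binomial, with mean $R$ and variance at most $R$. By Lemma 7,
$$f(H_\ell)=q\,\mathbb E\min(R,Z)=q\bigl(R-\tfrac12\mathbb E|Z-R|\bigr)\ge q\bigl(R-\tfrac12\sqrt R\bigr)\ge M/2.$$

3. **$f(I)\le qb+|I|/q$ for all $I\subseteq A_\ell$.** An item $(x,\ell')\in I$ contributes a point outside $Y_\ell$ only if both $(x,\ell')$ and $(x,\ell)$ lie in $\Omega$. These are distinct items, so this has probability $q^{-2}$. Since $r_\Omega(Y_\ell)\le b$, the expected rank is at most $b+|I|/q^2$.

### 3.4 The lower bound

Suppose a GS valuation approximates $f$ within $\alpha$. Apply Lemma 5 with $\varepsilon=1/q$. The three estimates give
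$$u(W_x)\le\alpha q,\qquad u(H_\ell)\ge\frac M2-\frac{\alpha M}q,\qquad u(A_\ell)\le\alpha qb=\frac{\alpha M}q.$$
For $x\in X_\ell$, the set $A_\ell$ contains $W_x-(x,\ell)$. By (1) and submodularity,
$$u(H_\ell)\le u(A_\ell)+\sum_{x\in X_\ell}u\bigl((x,\ell)\mid W_x-(x,\ell)\bigr).$$
Average over $\ell$ and group the terms of the last sum by $x$. By (2), its average is at most
$$\frac1{|\Lambda|}\sum_{x\in X}u(W_x)\le\frac{|X|}{|\Lambda|}\,\alpha q=\frac{\alpha M}q,$$
because $|X|/|\Lambda|=M/q^2$. Hence $M/2\le3\alpha M/q$, that is,
$$\alpha\ge q/6=\Omega\bigl((m/\log m)^{1/7}\bigr).$$
For other values of $m$, take the largest $q$ that fits and add items that never contribute value. $\blacksquare$

## 4. Proof of Theorem 1(b)

We do not optimize the exponent. Let $k\ge1$, $d=1600k$ and $E=\{0,1\}^d$. Let $B(a)$ be the Hamming ball of radius $0.4d$ about $a$.

The first step shows that, for any submodular valuation, a random ball almost spans a random item.

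**Lemma 8.** Let $u$ be a submodular valuation on $E$, and let $a,g$ be independent and uniform in $E$. Then $\mathbb E\,u(g\mid B(a))\le2e^{-k}u(E)$.

*Proof.* Let $N=\lceil e^k\rceil$ and choose $z\in E$ uniformly. Form pairs $(a_i,g_i)$, for $1\le i\le N$, starting from $a_i=g_i=z$. Independently for each $i$ and each coordinate:

- with probability $1/4$, flip the coordinate in $a_i$ only;
- with probability $1/4$, flip it in $g_i$ only;
- otherwise do nothing.

Each pair $(a_i,g_i)$ is uniform on $E\times E$. For $j\ne i$, the vectors $a_i$ and $g_j$ differ in each coordinate independently with probability $3/8$. Hoeffding's inequality gives
$$\Pr[g_j\notin B(a_i)]\le e^{-2d/40^2}=e^{-2k}.$$

If $g_1,\dots,g_{i-1}$ all lie in $B(a_i)$, then $u(g_i\mid B(a_i))\le u(g_i\mid\{g_1,\dots,g_{i-1}\})$. In any case $u(g_i\mid B(a_i))\le u(E)$. The marginals $u(g_i\mid\{g_1,\dots,g_{i-1}\})$ sum to at most $u(E)$. Averaging over $i$ gives
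$$\mathbb E\,u(g\mid B(a))\le\Bigl(\frac1N+(N-1)e^{-2k}\Bigr)u(E)\le2e^{-k}u(E).\qquad\square$$

Let $J$ be a uniformly random $k$-subset of the coordinates, and define
$$f(S)=\mathbb E_J\,\bigl|\{g|_J:g\in S\}\bigr|.$$
This is a coverage valuation, and $f(E)=2^k$. Put $\varepsilon=e^{-k/200}$.

Fix $a$. Call a pattern in $\{0,1\}^J$ *close* if it is within distance $0.45k$ of $a|_J$. By Hoeffding's inequality, at most $\varepsilon2^k$ patterns are close. For $g\in B(a)$, the same inequality for sampling without replacement [Ho] shows that $g|_J$ fails to be close with probability at most $\varepsilon$. Hence
$$f(I)\le\varepsilon2^k+\varepsilon|I|\qquad\text{for all }I\subseteq B(a).$$

Suppose a GS valuation approximates $f$ within $\alpha$, and take $u$ from Lemma 5. Then $u(B(a))\le\alpha\varepsilon2^k$ and $u(E)\le\alpha2^k$.

Let $H$ be the set formed by $2^k$ independent uniform items, and let $a$ be uniform and independent of them. Each pattern is hit with probability at least $1-1/e$, so $\mathbb Ef(H)\ge2^k/2$. Lemma 5(i), inequality (1) and Lemma 8 give
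$$\frac{2^k}2-\alpha\varepsilon2^k\ \le\ \mathbb E\,u(H)\ \le\ \alpha\varepsilon2^k+2^k\cdot2e^{-k}\cdot\alpha2^k.$$
Since $(2/e)^k\le\varepsilon$, this yields $\alpha\ge1/(8\varepsilon)=m^c/8$, where $c=1/(320000\ln2)$. Padding handles other values of $m$. $\blacksquare$

## 5. Proof of Theorem 2

This section is independent of the previous ones. Fix a submodular valuation $f$. Call a set $I$ *$t$-independent* if $f(J)\ge t|J|$ for every $J\subseteq I$.

A *partition matroid* is given by disjoint blocks $B$ with integer capacities $c_B\ge0$. Its rank function is $r(S)=\sum_B\min(c_B,|S\cap B|)$, which we use for all $S\subseteq E$.

### 5.1 One round

The idea is to pack sets of low value twice, with the second packing spread thinly across the first. Items that miss either packing are described by a partition matroid. At least half of the items in both packings are nearly spanned by one set of small value, and can be discarded. The sampling step is in the spirit of Karger's sampling lemma for matroids [K].

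**Lemma 9.** Let $U\subseteq E$, let $t,\lambda>0$, and let $R$ be a positive integer. There are a partition $U=V\sqcup D\sqcup U'$ and a partition matroid on $V$, with rank function $r$, such that:

(a) $t\,r(S)\le2\lambda f(S)$ for all $S$;

(b) if $I$ is $t$-independent and $|I|\le R$, then $I\cap V$ is independent in the matroid;

(c) if $I$ is $t$-independent, then $|I\cap D|\le32R|U|/\lambda^3$;

(d) $|U'|\le|U|/2$.

*Proof.* Call a set $W$ *light* if $f(W)<t|W|/\lambda$.

**The two packings.** Let $B_1,\dots,B_n$ be a maximal family of disjoint light subsets of $U$, each of size at most $R$. Put $P=U\setminus\bigcup_iB_i$.

Call $T\subseteq U\setminus P$ *thin* if $|T\cap B_i|\le R/\lambda$ for all $i$. Take a maximal family $\mathcal T$ of disjoint sets that are both thin and light. Let $Z$ be its union, and put $Q=U\setminus(P\cup Z)$.

Let $V=P\cup Q$. The matroid has the block $P$ with capacity $R$, and the blocks $Q\cap B_i$ with capacity $\lfloor R/\lambda\rfloor$.

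**Proof of (a).** Let $K\subseteq S\cap V$ be independent. By maximality of the two packings, neither $K\cap P$ nor $K\cap Q$ is light. So each has at most $\lambda f(S)/t$ elements.

**Proof of (b).** We have $|I\cap P|\le R$ and $t|I\cap B_i|\le f(B_i)<tR/\lambda$.

**A set that nearly spans half of $Z$.** If $Z=\emptyset$, take $D=U'=\emptyset$ and we are done. Otherwise we find a set $F$ with
$$f(F)\le\frac{16tR|U|}{\lambda^3},\qquad\sum_{g\in Z}f(g\mid F)\le\frac{t|Z|}4. \tag{4}$$

Put $p=8R/\lambda^2$, and note that $\sum_if(B_i)\le t|U|/\lambda$. If $p\ge1$, then $F=\bigcup_iB_i$ satisfies (4).

Suppose $p<1$. Select each $B_i$ independently with probability $p$, and let $F$ be the union of the selected sets. Then
$$\mathbb Ef(F)\le\frac{pt|U|}{\lambda}=\frac{8tR|U|}{\lambda^3}. \tag{5}$$
Let $\xi_i$ indicate that $B_i$ is selected, and let $F_{<i}$ be the union of the selected sets of smaller index. For $T\in\mathcal T$,
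$$f(T)\ge f(T\cap F)=\sum_i\xi_i\,f(T\cap B_i\mid T\cap F_{<i}).$$
The variable $\xi_i$ is independent of $F_{<i}$. Taking expectations and then using submodularity,
$$f(T)\ge p\sum_i\mathbb Ef(T\cap B_i\mid T\cap F_{<i})\ge p\sum_i\mathbb Ef(T\cap B_i\mid F).$$
Each $g\in T\cap B_i$ has $f(g\mid F)\le f(T\cap B_i\mid F)$. Since $T$ is thin and light,
$$\sum_{g\in T}\mathbb Ef(g\mid F)\le\frac R\lambda\cdot\frac{f(T)}p\le\frac{Rt|T|}{p\lambda^2}=\frac{t|T|}8.$$
Summing over $\mathcal T$ gives
$$\mathbb E\sum_{g\in Z}f(g\mid F)\le\frac{t|Z|}8. \tag{6}$$
Divide the random variables in (5) and (6) by the respective bounds and add them. The sum has expectation at most $2$. So in some outcome both ratios are at most $2$, which is (4).

**Proof of (c) and (d).** Let $D=\{g\in Z:f(g\mid F)\le t/2\}$ and $U'=Z\setminus D$. The second part of (4) gives $|U'|\le|Z|/2$, which proves (d).

If $I$ is $t$-independent, then (1) gives
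$$t|I\cap D|\le f(I\cap D)\le f(F)+\tfrac t2|I\cap D|.$$
So $|I\cap D|\le2f(F)/t$, and (c) follows from (4). $\square$

### 5.2 One scale

Put $C=150\,m^{1/3}$.

**Lemma 10.** Let $U\subseteq E$, $t>0$, and let $R$ be a positive integer. There is a partition matroid on a subset of $U$ whose rank function $r$ satisfies:

- $t\,r(S)\le Cf(S)$ for all $S$;
- $r(I)\ge R/2$ for every $t$-independent $I\subseteq U$ of size $R$.

*Proof.* Start with $U_0=U$. Apply Lemma 9 to $U_j$ with $\lambda_j=8m^{1/3}2^{-j/6}$, obtaining $V_j$, $D_j$ and $U_{j+1}$. Since $|U_j|\le m2^{-j}$, the process ends. Take the direct sum of the matroids on the sets $V_j$.

By Lemma 9(a),
$$t\,r(S)\le2\sum_j\lambda_jf(S)\le\frac{16m^{1/3}}{1-2^{-1/6}}f(S)\le Cf(S).$$
By Lemma 9(b) and (c),
$$R-r(I)=\sum_j|I\cap D_j|\le\sum_j\frac{32R\,m2^{-j}}{512\,m2^{-j/2}}=\frac R{16}\sum_j2^{-j/2}<\frac R2.\qquad\square$$

### 5.3 All scales

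We now use the standard grouping of marginal values by powers of two, as in [B+, CD]. Put $L=\lceil\log_2m\rceil+2$. For $t\in\{2^i:i\in\mathbb Z\}$, let
$$E_t=\{g\in E:t\le f(g)<4mt\}.$$
Each item lies in at most $L$ of these sets. For each nonempty $E_t$ and each $R\in\{1,2,4,\dots\}$ with $R\le m$, let $r_{t,R}$ be given by Lemma 10 with $U=E_t$. Define
$$h(S)=\max_{t,R}\,t\,r_{t,R}(S),\qquad\sigma(S)=\sum_{t,R}t\,r_{t,R}(S).$$
If $f=0$, take $h=\sigma=0$.

**Lemma 11.** We have $f/(16L)\le h\le Cf$ and $h\le\sigma\le CL^2f$.

*Proof.* The bounds $h\le Cf$ and $h\le\sigma$ are immediate. They also settle the case $f(S)=0$, since then every term vanishes. Fix $S$ with $f(S)>0$.

For the upper bound on $\sigma$, fix $R$. Ranks are integers, so a nonzero term has $t\le Cf(S)$. At most $L-2$ powers of two lie in $(Cf(S)/m,\,Cf(S)]$, and each contributes at most $Cf(S)$. Each smaller $t$ contributes at most $tm$, for a total of at most $2Cf(S)$. There are at most $L$ values of $R$, so $\sigma(S)\le CL^2f(S)$.

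For the lower bound on $h$, order $S$ and let $x_g$ be the marginal value of $g$ given its predecessors. Then $\sum_{g\in S}x_g=f(S)$. By submodularity, $\sum_{g\in J}x_g\le f(J)$ for all $J\subseteq S$.

Let $a=\max_{g\in S}f(g)$. The items with $x_g<a/(2m)$ contribute at most $f(S)/2$. Group the other items by the power of two $t$ with $t\le x_g<2t$. These $t$ lie in $(a/(4m),a]$, so there are at most $L$ groups. Hence some group $I_0$ satisfies $t|I_0|\ge f(S)/(4L)$.

This group is $t$-independent. It lies in $E_t$, because its items satisfy $t\le x_g\le f(g)\le a<4mt$. Choose $I\subseteq I_0$ whose size $R$ is a power of two with $R\ge|I_0|/2$. Then
$$h(S)\ge t\,r_{t,R}(I)\ge\frac{tR}2\ge\frac{f(S)}{16L}.\qquad\square$$

*Proof of Theorem 2.*

(a) The function $h$ approximates $f$ within $16CL$. Each item $g$ occurs in at most $L^2$ of the matroids. For each occurrence, record $R$, the block of $g$, the capacity of that block, and the difference $\lfloor\log_2f(g)\rfloor-\log_2t$. This takes $O(\log m)$ bits per occurrence.

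(b) For each block $B$ of each $r_{t,R}$, create $c_B$ slots. Join each of them to every item of $B$ by an edge of weight $t$. The resulting OXS valuation $v$ satisfies $v\ge h$, since a matching may use the slots of a single matroid. It satisfies $v\le\sigma$, since a matching of $S$ uses at most $r_{t,R}(S)$ slots of the matroid indexed by $(t,R)$. So $v$ approximates $f$ within $16CL^3$.

(c) For a block $B$ with $c_B\ge1$, throw its items independently and uniformly into $c_B$ bins. The expected number of bins hit by $S\cap B$ is a coverage valuation. It equals $c_B(1-(1-1/c_B)^{|S\cap B|})$, which lies between $1-1/e$ and $1$ times $\min(c_B,|S\cap B|)$; compare [D+]. Making this replacement in every term of $\sigma$ gives a coverage valuation between $(1-1/e)\sigma$ and $\sigma$. $\blacksquare$

## 6. Learning and optimality

In the PMAC model [BH], the learner receives pairs $(S,f(S))$ with $S$ drawn independently from an unknown distribution. With probability at least $1-\delta$, it must output a function $h$ with $h(S)\le f(S)\le\rho h(S)$ on a $1-\epsilon$ fraction of the distribution.

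*Proof of Corollary 3.* Let $n=mL^2$ and $\rho=16CL$. Let $\mathcal H$ be the class of functions $\max_{j\le n}w_jr_j$, where $w_j\ge0$ and each $r_j$ is a partition matroid rank function. By Lemma 11, some $h\in\mathcal H$ satisfies $h\le f\le\rho h$ everywhere. The learner outputs any member of $\mathcal H$ that satisfies these inequalities on the sample.

Consider the sets $\{(S,y):h(S)\le y\le\rho h(S)\}$ for $h\in\mathcal H$. There are $2^{\mathrm{poly}(m)}$ choices of $r_1,\dots,r_n$. For a fixed choice, the membership of $s$ given pairs is decided by comparing each $w_j$ with at most $2s$ thresholds. So at most $2^{\mathrm{poly}(m)}(4s+1)^n$ membership patterns occur, and the VC dimension is polynomial in $m$. By the sample bound for consistent learners [BEHW], $\mathrm{poly}(m,1/\epsilon,\log(1/\delta))$ samples suffice. $\blacksquare$

The lower bounds of [BH] show that the exponent $1/3$ is optimal in Theorem 2(a) and Corollary 3. The lower bound of [D+] shows the same for Theorem 2(c).

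A side remark in [DFFP] states an $\Omega(\sqrt m)$ lower bound for approximating GS valuations by coverage valuations. The argument given there rests on [BH] and yields the exponent $1/3$. Theorem 2(c) shows that $1/3$ is the correct exponent.
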